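# Finite-time singularities for Hele-Shaw flow with surface tension, and rupture in its thin-film limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Hele-Shaw (one-phase Muskat) flow driven by surface tension alone can break down in finite time from smooth, nearly flat data. The solution cannot be continued even if the fluid is allowed to overlap itself, so the singularity is not a splash. We also prove that smooth positive periodic solutions of $h_t+(hh_{xxx})_x=0$ can reach zero in finite time. Both results hold for explicit $H^1$-open sets of even data.

## 1. Introduction

### The problem and previous results

We study a periodic thread of fluid, initially $\{|y|<h_0(x)\}$, that moves by
$$\Delta p=0\ \text{ in the fluid},\qquad p=\kappa\ \text{ on its boundary},\qquad \text{normal velocity}=-\partial_np. \tag{HS}$$
Here $\kappa$ is the curvature, positive for a disc. The upper half of the thread solves the one-phase Muskat problem over a flat impermeable bottom. The thin-thread limit [19, 24] is
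$$h_t+(hh_{xxx})_x=0. \tag{TF}$$

Local well-posedness of the Hele-Shaw and Muskat problems with surface tension is classical [13]. It holds at all subcritical Sobolev regularities, by Nguyen [26] and Matioc–Matioc [23], and has recently been extended to log-critical spaces [27]. Global existence is known under smallness assumptions [11, 20]. These theories leave open whether singularities actually form. The known breakdown and splash theorems [6, 7] concern the problem without surface tension.

Constantin, Dupont, Goldstein, Kadanoff, Shelley and Zhou [9] asked in 1993 whether a smooth positive solution of (TF) can reach zero in finite time. Numerics and formal asymptotics indicate that it can [2, 29], and likewise for the full flow [1]. The best rigorous results we know are the following.

* Constantin, Elgindi, Nguyen and Vicol [10] proved that (TF), forced by a pressure at the boundary, pinches off in finite *or infinite* time.
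* For $h_t+(h^nh_{xxx})_x=0$, Beretta, Bertsch and Dal Passo [3] obtained rupture for $n<1/2$. The recent preprint [28] proves rupture on the torus for $0<n<1$. The Hele-Shaw exponent $n=1$ is not covered.
* Pinch-off was recently proved for a different flow, surface diffusion in $\mathbb R^3$ [30].

### Results

Let $\mathbb T=\mathbb R/P\mathbb Z$, and write $|x|$ for the distance to $0$. Fix $g\in C^4([0,P])$ with $g(P-x)=g(x)$, $g>0$ on $(0,P)$, and
$$g(x)=\tfrac12x^2-\tfrac V6x^3+O(x^4)\quad\text{as }x\downarrow0,\qquad V>0 .$$
An example is $g=\frac12x^2(1-x/P)^2$. Define
$$g_L=0\ \text{ on }[-L,L],\qquad g_L(x)=g\Big(\frac{P(x-L)}{P-2L}\Big)\ \text{ on }[L,P-L].$$
Our data are drops joined by a thin film:
$$h_0\in C^\infty(\mathbb T)\text{ is even and positive},\qquad \|h_0-g_L\|_{H^1}\le L^3. \tag{1}$$
For instance, mollify $g_L$ and add a small constant.

**Theorem A.** Let $\varepsilon>0$, let $L$ be sufficiently small depending on $g$ and $\varepsilon$, and assume (1). The maximal positive smooth solution of (TF) has lifespan $T^*\le(1+\varepsilon)L/V$, and $\min_xh(x,t)\to0$ as $t\uparrow T^*$.

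A solution of (HS) may cease to be a graph, or collide with itself, while remaining smooth. To exclude these forms of breakdown we allow immersed domains.

A *smooth solution of* (HS) *on $[0,T]$* is a smooth family of orientation-preserving immersions $Z_t:\mathbb T\times[-1,1]\to\mathbb T\times\mathbb R$, with $Z_0(x,y)=(x,yh_0(x))$, such that (HS) holds on the annulus with the pulled-back flat metric. We require $Z_t$ to commute with the reflections in $x$ and in $y$. The usual local solution has these symmetries by uniqueness.

**Theorem B.** There is an absolute constant $\delta\in(0,\frac1{100})$ with the following property. Suppose $|g'|\le\delta/2$, let $\varepsilon>0$, let $L$ be sufficiently small depending on $g$ and $\varepsilon$, and assume (1). Then (HS) has no smooth solution on $[0,(1+\varepsilon)L/V]$, embedded or immersed.

The example above satisfies the slope condition for small $P$. Theorem B does not identify the first singularity. We expect pinch-off, but we do not exclude an earlier blow-up of curvature. We do not treat two viscous phases.

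### The idea

Two fronts approach $x=0$ with speed close to $V$. This is the scenario of merging pinch points observed by Almgren, Bertozzi and Brenner [2]. Call the neck *dry* if $h\le g/2$ somewhere.

Dryness gives a boundary condition at $x=0$ for the linearized equation. With this condition, the linearized equation is the radial biharmonic heat equation in $\mathbb R^2$. Its regularity makes a relative energy decay at small scales, and that decay in turn implies dryness. So a smooth solution stays dry. But in a dry solution the fronts keep their speed, and they cannot cross.

For (HS), we cannot show that the interface stays a graph. We show that it is a graph whenever the dissipation is not too large, and we cross the remaining times with a reverse Hölder inequality.

We borrow several ideas: Bernis's integral inequalities [4], linearization at zero-contact-angle fronts [18], relative interface energies [14], control of geometry by energy and dissipation and the resulting splitting of times [8, 15], Gehring's argument [17], and Loeper's use of optimal transport [21].

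For Theorem A alone, Section 3, Lemma 5 and condition (C3) can be skipped.

## 2. Notation and basic identities

We treat both equations together. Constants $c,C$ depend only on $g$ unless stated otherwise.

For (HS), let $\Omega_t$ be the upper half of the immersed annulus. It is bounded by the *axis*, which covers $\{y=0\}$ once, and by the free boundary $\Gamma_t$. Put $u=-\nabla p$. For (TF), put $\Omega_t=\{0<y<h\}$, $p=\kappa=-h_{xx}$ and $u=-\nabla p$.

Let $H,J,\mathfrak d$ be the densities of the projections to the $x$-axis of the measures $dA$, $u_1dA$, $|u|^2dA$ on $\Omega_t$. Put $D=\int_{\mathbb T}\mathfrak d$ and $D_r=\int_{|x|<r}\mathfrak d$. Let $\mathcal L$ be the length of $\Gamma_t$ for (HS), and $\frac12\int h_x^2$ for (TF). Then
$$H_t+J_x=0,\qquad J^2\le H\mathfrak d,\qquad \dot{\mathcal L}=-D. \tag{2}$$
Mass is conserved and $\mathcal L$ bounds the total variation of $H$, so $H\le C$.

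### Good times

For (HS), a time is *good* if the tangent angle $\vartheta$ of $\Gamma_t$ satisfies $|\vartheta|\le\delta$. Then $\Gamma_t$ is a graph $y=h(x)$. Counting preimages by the winding number shows that $h>0$, that $\Omega_t$ is the embedded region $\{0<y<h\}$, and that $H=h$. We put $s=\sin\vartheta$.

For (TF), every time is good and $s=h_x$. In both cases $h_x=\mu s$ with $1\le\mu\le1+\delta^2$.

At a good time let $w=h^{-1}\int_0^hp\,dy$ and $\nu=\kappa-w$. For (TF), $\nu=0$. Cauchy–Schwarz on vertical segments and differentiation of $hw$ give
$$s_x=-w-\nu,\qquad J=-hw_x+h_x\nu,\qquad \nu^2\le\sup_y(p-w)^2\le h\mathfrak d,\qquad hw_x^2\le4\mathfrak d. \tag{3}$$

**Lemma 1.** At a good time, $F=s^3w/h+s^5/(5h^2)$ satisfies
$$F_x+c\,s^6/h^3\le C\mathfrak d. \tag{4}$$

*Proof.* Put $\mathsf a=sw/\sqrt h$ and $\mathsf b=s^3/h^{3/2}$. Then
$$F_x=-\big[3\mathsf a^2+(1+\mu)\mathsf a\mathsf b+\tfrac25\mu\mathsf b^2\big]+\mathsf b\sqrt h\,w_x-(3\mathsf a+\mathsf b)\,s\nu/\sqrt h .$$
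The quadratic form is uniformly positive definite, and $|s\nu|\le|\nu|$. Apply Young's inequality and (3). ∎

### Relative energy

Let $q(x)$ and $\eta(x)\ge0$ be Lipschitz. For (HS), assume $|q|\le\frac12$ on the support of $\eta$, and put
$$\xi_q=(-q,\sqrt{1-q^2}),\qquad Q[q,\eta]=\int_{\Gamma_t}\eta\,(1-\xi_q\cdot n).$$
For (TF), put $Q[q,\eta]=\frac12\int\eta(h_x-q)^2$. At good times, $Q[q,\eta]$ is comparable to $\int\eta(s-q)^2$. At all times, the divergence theorem gives
$$Q[q,\eta]=\mathcal L_\eta+\int(\eta q)'H+\text{const}, \tag{5}$$
where $\mathcal L_\eta$ is $\mathcal L$ with the weight $\eta$, and the constant does not depend on time.

For $|k-1|\le\frac1{10}$ and $L\ge0$, let
$$q_{k,L}(x)=k\,\mathrm{sgn}(x)\,(|x|-L)_+ .$$
Let $h_{k,L}$ be the height function with $s=q_{k,L}$ that vanishes at $0$. It describes two fronts of curvature $k$ at $\pm L$. Until Section 7, $L$ is a free parameter.

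All radii $r$ are taken so small that $0.4x^2\le g\le0.6x^2$ and $|q_{k,L}|\le\frac12$ for $|x|\le r$. At good times define
$$E_r(t;k,L)=\int_{|x|<r}(s-q_{k,L})^2+\int_{|x|<L}h .$$
A good time $t$ is *dry* if $h(x,t)\le g(x)/2$ for some $x$.

## 3. Recovering the graph property

This section concerns (HS) only.

**Lemma 2.** Let $0<\beta,\delta_1\le\delta$ and $|q|\le\sin\delta_1$. Suppose that at some time $Q[q,1]\le Q$, where $Q>0$ and $Q(1+\sqrt D)\le c\beta^9$ with $c$ sufficiently small. Then $|\vartheta|\le\delta_1+4\beta$ on $\Gamma_t$.

*Proof.* Work on the universal cover of $\Omega_t$. Orient $\Gamma$ from left to right, with unit tangent $\tau$.

*Long arcs.* The set where $\tau$ makes an angle greater than $\delta_1+\beta$ with $e_1$ has length at most $CQ\beta^{-2}$ per period. Put $l_0=C'Q\beta^{-3}$ with $C'$ large. On an arc of length $l\ge l_0$, this set occupies a fraction that is a small multiple of $\beta$. Hence:

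(∗) The vector joining the endpoints of an arc of length $l\ge l_0$ has length at least $l/2$ and makes an angle at most $\delta_1+2\beta$ with $e_1$.

*Chords.* For $z\in\Gamma$ and $\alpha\in[\beta,\pi-\beta]$, follow the straight ray into the fluid in the direction $\mathbf e=e^{-i\alpha}\tau(z)$. Say that it *returns* if it meets the boundary again, and does so first at a point $z'\in\Gamma$. Let $d=d(z,\alpha)$ be the length of this chord.

The chord and the arc from $z$ to $z'$ bound a disc $\Delta$ in the fluid. By (∗), its perimeter is at most $C(l_0+d)$. By Green's formula, its area is at most $C(l_0+d)^2$. The normal to the chord is orthogonal to $\mathbf e$, and $pn=-\tau'$ on $\Gamma$. Therefore
$$|(\tau(z')-\tau(z))\cdot\mathbf e|=\Big|\int_\Delta \mathbf e\cdot\nabla p\Big|\le C(l_0+d)\sqrt D .$$
If $d\le100\beta^{-4}l_0$, the right side is at most $\beta^2/10$. The arrival angle $\alpha'$ then satisfies $\sin\alpha'\ge\frac12\sin\alpha$. So the arrival is transversal, nearby rays return, $d$ is smooth, and
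$$|\partial_\alpha\log d|=|\cot\alpha'|\le2/\sin\alpha. \tag{6}$$

A limit of such returning rays also returns, with no greater length. Indeed, the limiting segment has positive length, since $\Gamma$ is smooth and $\alpha\in[\beta,\pi-\beta]$. It ends on $\Gamma$. It cannot touch the axis, because it would then be tangent to the axis and hence contained in it.

*There are no short chords.* Call $z$ *trapped* if some ray from $z$ returns with $d\le2l_0$. The set of trapped points is closed.

If $z$ is trapped, then (6) and continuation in $\alpha$ show that all its rays return, with $d\le32\beta^{-4}l_0$. One of these rays makes an angle greater than $\delta_1+2\beta$ with both $e_1$ and $-e_1$. By (∗), it has $d<l_0$. Hence the set of trapped points is also open.

A shortest path from the axis to $\Gamma$ is a segment normal to $\Gamma$. The normal ray from its endpoint does not return, so that endpoint is not trapped. Thus no point is trapped.

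*Conclusion.* If the assertion fails, then by continuity $\tau(z)=e^{\pm i(\delta_1+4\beta)}$ at some $z$. Take $\alpha=\beta$ for the plus sign and $\alpha=\pi-\beta$ for the minus sign. The ray points upward, at an angle $\delta_1+3\beta$ to the horizontal. It must meet the boundary, since $y$ is bounded. It cannot arrive at the axis while moving upward. So it returns, and $d<l_0$ by (∗). This is a contradiction. ∎

**Lemma 3.** Let $a$ be a good time with $|\vartheta|\le\delta_1$ and $D(a)\le M$, where $M\ge1$. Let $t>a$ and suppose $\int_a^t\sqrt D\le M^{-3/2}$. Then there is $q$ with $|q|\le\sin\delta_1$ and $Q[q,1](t)\le CM^{-5/9}$.

*Proof.* We first show that $\|\kappa\|_2^2\le CM^{2/3}$ at time $a$. Integrating (4) over $\mathbb T$ and using Hölder's inequality gives $\int s^2/h\le CM^{1/3}$. Put
$$\tilde h=\min(h,M^{-1/3}),\qquad \tilde w=\int_0^1p(x,h-z\tilde h)\,dz .$$
Then $\tilde h\tilde w_x^2\le C\mathfrak d$, $(\kappa-\tilde w)^2\le\tilde h\mathfrak d$ and $\int s^2/\tilde h\le CM^{1/3}$. Since $\kappa=-s_x$,
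$$\|\kappa\|_2^2=\int s\tilde w_x+\int\kappa(\kappa-\tilde w)\le CM^{2/3}+M^{1/3}\|\kappa\|_2 .$$
This proves the bound.

Let $q$ be the mollification of $s(\cdot,a)$ at scale $\ell$. Then $Q[q,1](a)\le C\ell^2M^{2/3}$ and $\|q''\|_2\le C\ell^{-1}M^{1/3}$. By (2) and (5),
$$Q[q,1](t)\le Q[q,1](a)+\int_a^t\!\!\int q''J\le C\ell^2M^{2/3}+C\ell^{-1}M^{-7/6}.$$
Choose $\ell=M^{-11/18}$. ∎

## 4. A local energy inequality

Let $I$ be a compact time interval, $|k-1|\le\frac1{10}$, $0\le L\le r/2$ and $0<X\le r^3$. We say that $\mathcal C(I,r,k,L,X)$ holds if the following conditions are satisfied.

* **(C1)** $\int_ID_r\le X$, and $E_r(t;k,L)\le X$ at all good times in $I$.
* **(C2)** At all good times in $I$, $\frac34g\le h\le\frac54g$ on $\{|x|\ge r/2\}$.
* **(C3)** This is required for (HS) only. We have $D\le1/X$ at both endpoints of $I$, and $\int_{I\cap\{D>1/X\}}D\le X$. Every time in $I$ with $D\le1/X$ is good and satisfies $|\vartheta|\le\delta-X^{1/200}$.

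Under (C3), the set $I\cap\{D>1/X\}$ has measure at most $X^2$ and contains all times in $I$ that are not good.

**Lemma 4.** Assume $\mathcal C(I,r,k,L,X)$.

1. If $L^3\ge10X$, every good time in $I$ is dry.
2. At a dry time in $I$, $h(0,t)\le C(L^2+X^{2/3})$.
3. Suppose $h(0,t')\le\sqrt{Xr}$ at a good time $t'\in I$. Then $|h-h_{k,L}|\le C\sqrt{Xr}$ on $\{|x|\le r\}$ at all good $t\in I$ with $|t-t'|\le2r^2$.

*Proof.* For 1, note that $\int_{|x|<L}h\le L^3/10<\int_{|x|<L}g/2$.

By (C1), at good times
$$|h(x)-h(0)-h_{k,L}(x)|\le C\sqrt{X|x|}\qquad(|x|\le r). \tag{7}$$
At a dry time, (C2) gives $x\in(0,r/2)$ with $h(x)\le0.3x^2$. Then
$$h(0)+0.45(x-L)_+^2\le0.3x^2+C\sqrt{Xx}.$$
Hence $x\le C(L+X^{1/3})$, and 2 follows.

For 3, fix a bump function $\varphi$ supported in $(-1,1)$ and put $m(t)=\int\varphi(x/r)^2H$. By (2), $|\frac d{dt}\sqrt m|\le Cr^{-1}\sqrt{D_r}$. Also $m(t')\le Cr^3$. Thus $|m(t)-m(t')|\le Cr\sqrt{Xr}$. Combine this with (7). ∎

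The next proposition passes to a smaller scale. Given $\rho,k',L'$, write
$$\mathcal A=\{\rho\le|x|\le2\rho\},\qquad A(t)=\int_{\mathcal A}(s-q_{k',L'})^2 .$$

**Proposition E.** There is a constant $C_1$, and for each $\lambda\in(0,\frac14]$ a radius $\rho_0(\lambda)>0$, such that the following holds. Assume $\mathcal C(I,r,k,L,X)$ with $I=[t_0,t_1]$. Let $\rho\le\min(r/2,\rho_0)$, $|k'-1|\le\frac1{10}$, $0\le L'\le\rho/2$ and $X\le\rho^3$. Assume that (C2) holds with $\rho$ in place of $r$, and that $A\le\rho^3$ at good times in $I$. If
$$C_1\Big[E_{2\rho}(t_0;k',L')+\rho^{-2}\int_{I\cap\mathrm{good}}A\,dt+\rho^2X+\lambda^{7/6}X\Big]\le\lambda X, \tag{8}$$
then $\mathcal C(I,\rho,k',L',\lambda X)$ holds.

The rest of this section proves the proposition. We write $k,L,q$ for $k',L',q_{k',L'}$.

### The flux at good times

Let $\zeta$ be a standard even cutoff, equal to $1$ for $|x|\le\rho$ and to $0$ for $|x|\ge2\rho$. Put $\eta=\zeta^4$ and $D_\eta=\int\eta\mathfrak d$. At all times define
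$$\mathcal E=Q[q,\eta]+k\int_{|x|<L}H=\mathcal L_\eta+\int(k\eta+\eta'q)H+\text{const}.$$
This is a nonnegative $C^1$ function of time. At good times, $cE_\rho\le\mathcal E\le CE_{2\rho}$.

At a good time, the first variation of $\mathcal E$ with respect to $h$ is the trace on $y=h$ of
$$\Psi=\eta(p+k)-\eta'(s-q).$$
We have $\nabla\Psi=\eta\nabla p+Ye_1$, where
$$Y=\eta'(p+k)+\eta'(\kappa+k)-\eta''(s-q).$$
Consequently $\dot{\mathcal E}=\int_\Omega u\cdot\nabla\Psi=-D_\eta+\int_\Omega u_1Y$.

On $\mathcal A$, $h$ is comparable to $\rho^2$. Put $\omega=\rho\zeta\zeta'$. By (3),
$$\int_\Omega Y^2/\eta\le C\int\omega^2(w+k)^2+C\rho^{-2}A+C\rho^2D_{2\rho}.$$
Replace one factor $w+k$ by $-(s-q)_x-\nu$ and integrate by parts. Since $\omega^4\le C\eta$, Young's inequality and (3) give
$$\int\omega^2(w+k)^2\le C\rho^{-1}\sqrt{AD_\eta}+C\rho^{-2}A+C\rho^2D_{2\rho}. \tag{9}$$
So for every $\gamma>0$,
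$$\int_\Omega Y^2/\eta\le\gamma D_\eta+C_\gamma\rho^{-2}A+C\rho^2D_{2\rho}. \tag{10}$$
In particular, at good times,
$$\dot{\mathcal E}+\tfrac12D_\eta\le C\rho^{-2}A+C\rho^2D_{2\rho}. \tag{11}$$
For (TF), integrating (11) proves the proposition.

### Crossing the other times

For (HS) we use the following fact from optimal transport [25, 12]. Let $\chi_a,\chi_b\le1$ be compactly supported densities of equal mass on the flat cylinder. There is a map $\mathsf T$ from $\chi_a$ to $\chi_b$ that is optimal for the quadratic cost. Its geodesic interpolants push $\chi_a$ forward to densities that are at most $1$.

**Lemma 5.** Let $a<b$ be good times in $I$. Suppose $D(a)\le M$ with $M\ge1$, and $W:=\int_a^b\sqrt D\le\rho^{9/2}$. If $\delta$ and $\rho$ are small, then
$$\mathcal E(b)-\mathcal E(a)+\int_a^bD\le\tfrac{10}7\sqrt M\,W .$$

Nothing is assumed about the shape of the fluid between $a$ and $b$.

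*Proof.* The left side equals $\mathcal O(a)-\mathcal O(b)$, where $\mathcal O=\mathcal L+k\int H-\mathcal E$. On graphs, $\mathcal O$ is a convex functional of $h$. Its first variation at time $a$ is the trace $\phi$ of $\Phi=p+k-\Psi$. With $f=h_b-h_a$, we obtain
$$\mathcal O(a)-\mathcal O(b)\le-\int\phi f\,dx. \tag{12}$$

*Bounds on $\Phi$.* We have $\nabla\Phi=(1-\eta)\nabla p-Ye_1$. By (10) and $A\le\rho^3$,
$$\|\nabla\Phi\|_{L^2(\Omega_a)}\le(1+o(1))\sqrt M\qquad\text{as }\rho\to0 .$$
Extend $\Phi$ by the reflection $y\mapsto2h_a-y$, and by zero on $\{|x|\le\rho\}$, to the set
$$\mathcal R=\{0\le y\le2h_a\}\cup\{|x|\le\rho\}.$$
In this proof $C_0$ denotes absolute constants. We claim that
$$\|\nabla\Phi\|_{L^2(\mathcal R)}\le(\sqrt2+C_0\delta+o(1))\sqrt M,\qquad \|\Phi\|_{L^4(\mathcal R)}\le C\sqrt{M/\rho}. \tag{13}$$
The first bound is immediate. For the second, write
$$\Phi=(1-\eta)(w+k)+\eta'(s-q)+(1-\eta)(p-w).$$
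By (3) and (C2), the oscillation of $w$ on $\{|x|\ge\rho\}$ is at most $C\sqrt{M/\rho}$. By (9), $|w+k|$ obeys the same bound there. So does $|\eta'(s-q)|$, because $(s-q)_x=-(w+k)-\nu$ on $\mathcal A$ and $A\le\rho^3$.

Finally, $N=\int_0^h(p-w)^2dy$ satisfies $N\le h^2\mathfrak d$ and $|N_x|\le3h\mathfrak d$. Thus $N\le CM$, and
$$\int_\Omega(p-w)^4\le\int h\mathfrak dN\le CM^2.$$
This proves (13).

*Transport.* Let $\chi_a,\chi_b$ be the indicator functions of $\Omega_a,\Omega_b$. The flow of $u$ on the immersed surface preserves area. By Minkowski's inequality, it transports $\chi_a$ to $\chi_b$ with quadratic cost at most $W^2$. Hence $\mathsf T$ has cost at most $W^2$. Integration along its segments gives, for Lipschitz $\Theta$,
$$\Big|\int\Theta(\chi_b-\chi_a)\Big|\le\|\nabla\Theta\|_2\,W .$$
Take $\Theta=\mathrm{sgn}(f)\,(|f|-\delta|y-h_a|)_+^2$. The left side is at least $\frac12\|f\|_3^3$. Also $|\nabla\Theta|\le C_0\delta|f|$, on a set of vertical width $2|f|/\delta$, so $\|\nabla\Theta\|_2^2\le C_0\delta\|f\|_3^3$. Therefore
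$$\|f\|_3^{3/2}\le C_0\sqrt\delta\,W. \tag{14}$$

Next we integrate $\nabla\Phi$ along transport segments of length at most $c\rho$. These lie in $\mathcal R$. Indeed, if such a segment meets $\{|x|\ge\rho\}$, then $g$ varies on it by a factor at most $1.1$. By (C2), it satisfies $y\le1.1\cdot\frac54g<2h_a$.

The longer segments carry mass at most $CW^2/\rho^2$, and their endpoints lie in $\mathcal R$. For these we use Hölder's inequality. Thus
$$\Big|\int\Phi(\chi_b-\chi_a)\Big|\le\|\nabla\Phi\|_{L^2(\mathcal R)}W+C(W/\rho)^{3/2}\|\Phi\|_{L^4(\mathcal R)} .$$
The last term is at most $C\rho^{1/4}\sqrt M\,W$. Cauchy–Schwarz on vertical segments also gives
$$\Big|\int\phi f\,dx-\int\Phi(\chi_b-\chi_a)\Big|\le\|f\|_3^{3/2}\|\nabla\Phi\|_{L^2(\mathcal R)} .$$
By (13) and (14), the right side of (12) is therefore at most $(\sqrt2+C_0\sqrt\delta+o(1))\sqrt M\,W$. Since $\sqrt2<10/7$, the lemma follows. This fixes $\delta$. ∎

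### Proof of Proposition E for (HS)

Put $M_0=1/X$ and $M_1=M_0/\lambda$.

Let $t\in I$ satisfy $M_0<D(t)\le M_1$, and let $a$ be the last earlier time with $D(a)=M_0$. By (C3), $\int_a^t\sqrt D\le X^{3/2}$. Apply Lemma 3, and then Lemma 2 with $\beta=C_\lambda X^{1/162}$. For small $\rho_0$ we obtain, at time $t$,
$$|\vartheta|\le\delta-X^{1/200}+4\beta\le\delta-(\lambda X)^{1/200}.$$
So all times with $D\le M_1$ are good and satisfy the required angle bound.

Fix $M\in[M_0,M_1]$. Integrate (11) over $\{D\le M\}$, and apply Lemma 5 on each component of $\{D>M\}$. This is allowed because $W\le X^{3/2}\le\rho^{9/2}$. For every good $t\in I$, truncating the last component at $t$ if necessary, we get
$$\mathcal E(t)+\frac12\int_{[t_0,t]\cap\{D\le M\}}D_\eta+\int_{[t_0,t]\cap\{D>M\}}D\le\Lambda+\frac{10}7\sqrt M\int_{I\cap\{D>M\}}\sqrt D. \tag{15}$$
Here $\Lambda$ is a constant times the sum of the first three terms in the bracket of (8).

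Put $U(m)=\int_I\sqrt D\,(\sqrt D-m)_+$. With $t=t_1$ and $M=m^2$, inequality (15) gives
$$U\le\Lambda-\tfrac37mU'\qquad\text{for a.e. }m\in[\sqrt{M_0},\sqrt{M_1}].$$
Hence $m^{7/3}(U-\Lambda)$ is nonincreasing there. Since $U(\sqrt{M_0})\le X$,
$$\int_{I\cap\{D>M_1\}}D\le2U(\sqrt{M_1}/2)\le2\Lambda+C\lambda^{7/6}X .$$
Now (15) with $M=M_1$ bounds $E_\rho$ at good times, and also $\int_ID_\rho$, by $C(\Lambda+\lambda^{7/6}X)$. For $C_1$ large, (8) gives the remaining parts of (C1) and (C3). ∎

## 5. The front and the linearized problem

Consider a sequence of solutions and radii $r\to0$. We rescale by dividing
$$x,\ L,\ s,\ q,\ J\ \text{ by }r,\qquad t,\ h,\ H\ \text{ by }r^2,$$
and leaving $w,\nu,\mathfrak d$ unchanged. Then $E$ and $\int D\,dt$ are divided by $r^3$. The first two relations in (2), and (3) and (4), remain valid, with the improvement $\nu^2\le r^2h\mathfrak d$.

This section uses the rescaled variables. We also have parameters $e\to0$, $k\in[0.9,1.1]$ and $L\ge0$, and we usually omit the index of the sequence. Constants may depend on those in the hypotheses.

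**Lemma 6.** Suppose that at a good time
$$L\le Ce^{1/3},\qquad h(0)\le Ce^{2/3},\qquad E_1(k,L)+D_1\le Ce .$$
For small $e$ there is $L'\in[0,\frac12]$ such that
$$\|s-k(x-L)\|_{H^1(L',1)}\le C\sqrt e,\qquad |s(L')|\le Ce,\qquad \int_0^{L'}(s^2+h)\le Ce^{7/6}.$$

*Proof.* By (7), $|h-h_{k,L}|\le C(e^{2/3}+\sqrt{ex})$ on $[0,1]$. Thus $\|\nu\|_{L^2(0,1)}\le C\sqrt e$ and $\|w_x\|_{L^2(1/2,1)}\le C\sqrt e$. On $[\frac12,1]$ we have $(s-q_{k,L})_x=-(w+k)-\nu$. Testing against a bump function, we find that $|w+k|+|s-q_{k,L}|\le C\sqrt e$ there.

Let $L'\ge0$ be the smallest number such that $s>0$ and $w<-\frac12$ on $(L',1]$. Since $s(0)=0$, either $s(L')=0$ or $w(L')=-\frac12$.

*To the right of $L'$.* Here $h$ is increasing. Hence $\int_{L'}^x|\nu|\le C\sqrt{eh(x)}$. Put $z=x-L'$. Integrating $s_x\ge\frac12-\nu$ twice gives
$$h(x)\ge z^2/4-Cz\sqrt{eh(x)} .$$
So $h\ge z^2/5$. Hardy's inequality yields
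$$\int_{L'}^1(w+k)^2\le2(w(1)+k)^2+4\int_{L'}^1z^2w_x^2\le Ce. \tag{16}$$
This proves the first estimate.

*At $L'$.* Integrating (4) from $0$ gives
$$F(L')+c\int_0^{L'}s^6/h^3\le Ce. \tag{17}$$
If $s(L')=0$, then $F(L')=0$. Otherwise $s(L')>0$ and $w(L')=-\frac12$. By (16), $w$ reaches $-\frac34$ within a distance $Ce$ to the right. Cauchy–Schwarz gives $\frac1{16}\le Ce^2/h(L')$, so $h(L')\le Ce^2$. At $L'$ we then have
$$F=\frac{s^5}{5h^2}-\frac{s^3}{2h}\ge\frac{s^5}{10h^2}-C\sqrt h\ge\frac{s^5}{10h^2}-Ce .$$
In both cases, (17) gives $s(L')\le Ce$ and $\int_0^{L'}s^6/h^3\le Ce$.

*To the left of $L'$.* The first two estimates imply $|L'-L|\le C\sqrt e$. Hence $L'\le Ce^{1/3}$, and $h\le Ce^{2/3}$ on $[0,L']$. Hölder's inequality gives
$$\int_0^{L'}s^2\le Ce^{2/3}e^{1/3}(L')^{2/3}\le Ce^{11/9},\qquad \operatorname*{osc}_{[0,L']}\sqrt h\le Ce^{1/6}(L')^{5/6}\le Ce^{4/9}.$$
If $\min_{[0,L']}h\le e^{8/9}$, it follows that $\int_0^{L'}h\le Ce^{11/9}$.

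Otherwise (3) gives $\operatorname{osc}_{[0,L']}w\le Ce^{1/18}$, so $w\le-\frac14$ on $[0,L']$. Then $L'/4\le s(L')+\int_0^{L'}|\nu|\le C\sqrt e$, and $\int_0^{L'}h\le Ce^{7/6}$. ∎

**Lemma 7.** Fix $N\ge1$. Let the endpoints of the time intervals $I_n$ converge to those of a nondegenerate compact interval $I$, and let $k\to\bar k$. Assume:

* $L\le Ce^{1/3}$ and $\int_{I_n}D_N\le Ce$;
* at good times, $E_N(t;k,L)\le Ce$ and $|h-h_{k,L}|\le C\sqrt e$ on $[0,N]$;
* outside a set of measure $o(1)$, every time is good and satisfies $h(0,t)\le Ce^{2/3}$.

Put $\sigma_n=(s-q_{k,L})/\sqrt e$. Along a subsequence there is a weakly continuous $\sigma:I\to L^2(0,N)$ with the following properties.

**(a)** If $t_n\to t$ are good times, then $\sigma_n(t_n)\rightharpoonup\sigma(t)$. For compact intervals $K\subset(0,N)$,
$$\int_{I_n\cap\mathrm{good}}\|\sigma_n-\sigma\|_{L^2(K)}^2\,dt\to0,$$
where $\sigma$ is extended constantly in time outside $I$.

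**(b)** The function $\tilde\sigma(z,t)=\sigma(|z|^2/4,t)$, $z\in\mathbb R^2$, solves $\tilde\sigma_t+\frac{\bar k}2\Delta^2\tilde\sigma=0$ on the whole disc $|z|^2<4N$.

**(c)** Let $t_n\to t$ be good times with $h(0,t_n)=O(e^{2/3})$ and $D_1(t_n)=O(e)$. Then there are $L'\ge0$ with $k(L-L')/\sqrt e\to\sigma(0,t)$ such that, for all $b\in\mathbb R$ and $0<\rho\le1$,
$$e^{-1}E_\rho(t_n;k+b\sqrt e,L')\to2\int_0^\rho\big(\sigma(x,t)-\sigma(0,t)-bx\big)^2dx .$$

*Proof.* (a) Put $v_n=(H-h_{k,L})/\sqrt e$ and $j_n=J/\sqrt e$, so that $\partial_tv_n+\partial_xj_n=0$. As in Lemma 4, the mass of $H$ on compact subsets of $[0,N)$ is bounded at all times. For $\varphi\in C_c^\infty(0,N)$, (2) then shows that $\int j_n\varphi'$ is bounded in $L^2(I_n)$. So $\int v_n\varphi$ is equicontinuous in time.

At good times, $v_n$ is bounded in $H^1(0,N)$. After passing to a subsequence, there is thus a weakly continuous $v:I\to H^1$ such that $v_n(t_n)\to v(t)$, uniformly and weakly in $H^1$, whenever good times $t_n$ tend to $t$. Since $e^{2/3}=o(\sqrt e)$, the third hypothesis gives
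$$v(0,t)=0\qquad(t\in I). \tag{18}$$
At good times $\partial_xv_n=\mu_n\sigma_n$, where $1\le\mu_n\le2$ and $\mu_n-1\le Cr^2(s^2+q_{k,L}^2)$. Therefore $\sigma_n(t_n)\rightharpoonup\sigma(t):=v_x(t)$. In particular, $\sigma_n-\sigma\to0$ in $H^{-1}$, uniformly over good times.

Put $\pi_n=(w+k)/\sqrt e$. On $K$, at good times and for large $n$,
$$\partial_x\sigma_n=-\pi_n-\nu/\sqrt e. \tag{19}$$
Over the good times, $h\to\bar kx^2/2$ uniformly, $\sqrt h\,\partial_x\pi_n$ is bounded in $L^2_{t,x}$, and $\nu/\sqrt e\to0$ in $L^2_{t,x}$. Testing (19) against a bump function bounds a weighted mean of $\pi_n$. So $\sigma_n$ is bounded in $L^2_tH^1(K)$ over the good times. Interpolation gives the strong convergence.

(b) By (19), the weak limit of $1_{\rm good}\sqrt h\,\partial_x\pi_n$ is $-(\bar k/2)^{1/2}x\sigma_{xx}$. Thus $x\sigma_{xx}\in L^2((0,N)\times I)$.

The times that are not good have measure $o(1)$, so they contribute nothing to the distributional limit of $j_n$. By (3), for $x>0$,
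$$v_t+j_x=0,\qquad j=\tfrac{\bar k}2x^2\sigma_{xx}.$$
Since $j/x\in L^2$, we have $\gamma^{-1}\int_I\int_0^\gamma|j|\to0$ as $\gamma\to0$. Test functions therefore need not vanish at $x=0$.

Test with $\varphi_x$, where $\varphi\in C_c^\infty([0,N)\times\operatorname{int}I)$. Using (18), we find
$$\iint\sigma\varphi_t=\iint j\varphi_{xx}=\frac{\bar k}2\iint\sigma\,(x^2\varphi_{xx})_{xx}.$$
The last integrations by parts produce no boundary terms, because $\sigma_x\in L^2$ by Hardy's inequality.

Under $x=|z|^2/4$, area measure becomes $4\pi\,dx$, the Laplacian becomes $\partial_xx\partial_x$, and $\Delta^2$ becomes $\partial_x^2x^2\partial_x^2$. Smooth radial functions of $z$ are smooth functions of $x$. Since $\tilde\sigma$ is radial, radial test functions suffice. This proves (b).

(c) Take $L'$ from Lemma 6. The functions $\hat\sigma_n=(s-k(x-L))/\sqrt e$ are bounded in $H^1(L',1)$, and $L'\to0$. Extended constantly to $[0,L']$, they converge uniformly to $\sigma(\cdot,t)$, by (a). Evaluating at $L'$ gives $k(L-L')/\sqrt e\to\sigma(0,t)$. On $(L',1)$,
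$$\frac{s-(k+b\sqrt e)(x-L')}{\sqrt e}=\hat\sigma_n-\frac{k(L-L')}{\sqrt e}-b(x-L').$$
By Lemma 6, the interval $(0,L')$ contributes $o(e)$ to $E_\rho$. The claim follows. ∎

## 6. Decay while the neck is dry

We return to the original variables.

**Proposition D.** There are $\theta,\varepsilon_1\in(0,\frac14)$ and $C_2$ with the following property. Assume $\mathcal C(I,r,k,L,X)$ and $[t_*-r^2,t_*]\subset I$. Suppose that
$$|k-1|\le\tfrac1{20},\qquad r\le\varepsilon_1,\qquad e:=X/r^3\le\varepsilon_1,\qquad L^3\le10X,$$
and that all good times in $[t_*-r^2,t_*-\varepsilon_1r^2]$ are dry. Then $\mathcal C(I',\theta r,k',L',\theta^4X)$ holds for some $I',k',L'$ with
$$[t_*-\theta^2r^2,t_*]\subset I'\subset I,\qquad |k'-k|\le C_2\sqrt e .$$

*Proof.* We choose $\theta$ and $C_2$ below, depending only on $g$. Suppose the assertion fails along a sequence with $\varepsilon_1\to0$.

For (TF), put $t_1'=t_*$. For (HS), let $t_1'$ be the first time $t\ge t_*$ with $D\le1/X$. Then $t_1'-t_*\le X^2=o(r^2)$.

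Translate $t_*$ to $0$ and rescale by $r$ as in Section 5. By Lemma 4, $h(0,t)\le Ce^{2/3}$ at dry times, and $|h-h_{k,L}|\le C\sqrt e$ on $[0,1]$ at all good times in $[-1,t_1']$. So Lemma 7 applies with $N=1$.

Its limit satisfies $\|\sigma(t)\|_{L^2(0,1)}\le1$. By (b) and interior regularity for the biharmonic heat equation,
$$|\sigma|+|\sigma_x|+|\sigma_{xx}|+|\sigma_t|\le C_2\qquad\text{on }[0,\tfrac12]\times[-\tfrac12,0],$$
with an absolute constant $C_2$.

By Chebyshev's inequality, choose a dry time $t_0'\in[-2\theta^2,-\theta^2]$ with rescaled dissipation $D_1(t_0')\le2\theta^{-2}e$. For (HS), we also require the unscaled total dissipation at that time to be at most $1/X$. This excludes only a set of measure $o(1)$.

Pass to a subsequence with $t_0'\to\bar t$. Take $L'$ from Lemma 7(c), and put
$$b=\sigma_x(0,\bar t),\qquad k'=k+b\sqrt e,\qquad I'=[t_0',t_1'].$$
On $[0,2\theta]\times[-2\theta^2,0]$ we have $|\sigma-\sigma(0,\bar t)-bx|\le C\theta^2$. On $[\theta,2\theta]$,
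$$(s-q_{k',L'})/\sqrt e=\sigma_n-\sigma(0,\bar t)-bx+o(1).$$
Return to the original variables and put $\rho=\theta r$. Parts (a) and (c) of Lemma 7 give
$$E_{2\rho}(t_0';k',L')+\rho^{-2}\int_{I'\cap\rm good}A\le(C\theta^5+o(1))X,$$
with $C$ independent of $\theta$.

We apply Proposition E on $I'$ with $\lambda=\theta^4$. The choice of endpoints ensures $\mathcal C(I',r,k,L,X)$. The conditions $X\le\rho^3$, $A\le\rho^3$ and $L'\le\rho/2$ hold eventually, since $e\to0$. Condition (C2) holds at radius $\rho$ because the rescaled $h$ and $g$ converge uniformly to $\bar kx^2/2$ and $x^2/2$.

Finally, (8) follows from
$$C_1\big(C\theta^5+\theta^{14/3}+o(1)\big)\le\theta^4 .$$
This holds eventually if $\theta$ was chosen small enough. So the conclusion holds along the sequence, a contradiction. ∎

## 7. Proof of the theorems

Let $h_0$ satisfy (1). Suppose that a smooth solution exists on $[0,(1+\varepsilon)L/V]$, positive in the case of (TF). We derive a contradiction for small $L$. Constants may now depend on $\varepsilon$.

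### Step 1. A global estimate

Let $q_L$ be the function $s$ associated with the graph of $g_L$, and put $k_L=q_L'(L+)=1+O(L)$. The function $m=q_L'+k_L1_{\{|x|<L\}}$ is Lipschitz on $\mathbb T$, uniformly in $L$. By (5),
$$\mathcal G:=Q[q_L,1]+k_L\int_{|x|<L}H=\mathcal L+\int mH+\text{const}.$$
Hence $\dot{\mathcal G}=-D+\int m'J\le-\frac12D+C$. By (1), $\mathcal G(0)\le CL^4$. Therefore
$$\mathcal G(t)+\frac12\int_0^tD\le C(L^4+t). \tag{20}$$
We can thus choose times
$$t_0\in[0,L^4],\qquad t'\in[2L^{4/3},3L^{4/3}],\qquad t_1\in[(1+\tfrac\varepsilon2)L/V,(1+\varepsilon)L/V]$$
at which $D\le C$.

Since $|q_L-q_{k_L,L}|\le Cx^2$, at good times we have
$$E_\rho(t;k_L,L)\le C_3(\rho^5+\mathcal G(t)). \tag{21}$$

### Step 2. Control down to the parabolic scale

Let $I$ be $[t_0,t']$ or $[t_0,t_1]$. We claim that there are constants $\theta_0,B,K,R$ such that, for small $L$,
$$\mathcal C(I,r,k_L,L,Br^5)\quad\text{holds for all }r=\theta_0^jR\ge K|I|^{1/2}. \tag{22}$$
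Choose $\theta_0\le\frac12$ so that $\lambda=\theta_0^5$ satisfies $C_1\lambda^{1/6}\le\frac14$. Then take $B$ and $K$ large, $R$ small, and finally $L$ small.

Consider first $r=R$. Condition (C1) follows from (20) and (21). By (20) and conservation of mass, $h\to g$ uniformly at good times as $L\to0$, which gives (C2). Condition (C3) follows from (20) and Lemma 2, applied with $q=q_L$, $\delta_1=0.6\delta$ and $\beta=\delta/40$. In particular, $t_0$ is good.

Now suppose (22) holds at $r$. Note that $r\ge L^{2/3}$. Since $\mathcal G(t_0)\le CL^4$, we have $h(0,t_0)\le CL^{5/2}\le r^3$. By Lemma 4, at good times in $I$ and for $|x|\le r$,
$$|h-h_{k_L,L}|\le Cr^3,\qquad |h-g|\le C(r^3+Lr). \tag{23}$$
This gives (C2) at radius $\rho=\theta_0r$.

Apply Proposition E with the same $k_L,L$ and with $X=Br^5$. Here $A\le X\le\rho^3$. The bracket in (8) is at most
$$2C_3\rho^5+(\theta_0^{-2}K^{-2}+R^2+\lambda^{7/6})X .$$
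By our choices, this is at most $\lambda X/C_1$. So (22) follows by induction.

### Step 3. Every good time in $[t_0,t_1]$ is dry

Use (22) on $[t_0,t']$ at the smallest admissible radius. There $X\le CL^{10/3}\le L^3/10$. By Lemma 4, all good times in $[t_0,t']$ are dry.

Next use (22) on $I=[t_0,t_1]$ at the smallest admissible radius. This radius is comparable to $L^{1/2}$, and the corresponding bound $X_0$ is comparable to $L^{5/2}$. By (23), $|h-g|\le CL^{3/2}$ within this radius. Since $L^{3/2}=o(L^{4/3})$, it follows that
$$\mathcal C(I,r_0,k_L,L,X_0)\ \text{ holds with }r_0=L^{2/3},\qquad e_0:=X_0/r_0^3\le CL^{1/2}. \tag{24}$$

We now use the assumed smoothness. There is $c_*>0$, depending on the solution, such that $h\ge c_*$ at all good times in $I$. For (TF) this is positivity on a compact set. For (HS), $h(x,t)$ is the length of a path from the axis to $\Gamma_t$, and the pulled-back metrics are uniformly equivalent on $I$.

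By (C2), whenever $\mathcal C$ holds at radius $r$ on a subinterval of $I$, we have $c_*\le\frac54g(r)\le r^2$.

Let $t_*\in[t',t_1]$ be good, and suppose that all good times in $[t_0,t_*-\varepsilon_1c_*]$ are dry. Starting from (24), apply Proposition D repeatedly, as long as $L_j^3\le10X_j$. This produces $\mathcal C(I_j,r_j,k_j,L_j,X_j)$ with
$$r_j=\theta^jr_0,\qquad X_j=\theta^{4j}X_0,\qquad [t_*-r_j^2,t_*]\subset I_j .$$
The other hypotheses of Proposition D persist. Indeed, $X_j/r_j^3=\theta^je_0$ and $|k_j-k_L|\le C\sqrt{e_0}$. The dryness hypothesis holds because $r_j^2\ge c_*$.

The same lower bound on $r_j$ forces the iteration to stop. Hence $L_j^3>10X_j$ for some $j$, and $t_*$ is dry by Lemma 4. Induction in time steps of length $\varepsilon_1c_*$ proves the claim. The smallness required of $L$ does not depend on $c_*$.

By (24) and Lemma 4, we conclude that
$$h(0,t)\le CL^{5/3}\qquad\text{at all good times in }[t_0,t_1]. \tag{25}$$

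### Step 4. The fronts would have to cross

Suppose that such solutions exist for a sequence $L\to0$. Rescale as in Section 5 with $r=\sqrt L$, and put $e=L$. The rescaled position of the reference front is exactly $\sqrt e$. Estimate (25) becomes $h(0,t)\le Ce^{2/3}$.

Along a subsequence, the rescaled intervals $[t_0,t_1]$ converge to $[0,\bar T]$ with $\bar T\ge(1+\frac\varepsilon2)/V$. By (22) and (23), Lemma 7 applies for every $N$, with $\bar k=1$. A diagonal argument gives a limit $\sigma$ on $(0,\infty)\times[0,\bar T]$ with
$$\int_0^N\sigma(x,t)^2dx\le CN^5\qquad(N\ge1).$$
Since $\mathcal G(t_0)\le CL^4=o(r^5)$, the expansion of $g$ gives $\sigma(x,0)=-\frac V2x^2$.

So $\tilde\sigma$ is a weakly continuous tempered solution of $\tilde\sigma_t+\frac12\Delta^2\tilde\sigma=0$ on $\mathbb R^2$. By the Fourier transform, it is determined by its initial value. Hence
$$\sigma(x,t)=Vt-\tfrac V2x^2 .$$

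By Chebyshev's inequality, there are good rescaled times $t_n\in[(1+\frac\varepsilon4)/V,(1+\frac\varepsilon2)/V]$ with $D_1(t_n)=O(e)$. Let $t$ be a limit point. Lemma 7(c) gives numbers $L'\ge0$ with
$$1+\frac\varepsilon4\le Vt=\sigma(0,t)=\lim\frac{k_L(\sqrt e-L')}{\sqrt e}\le1 .$$
This is the desired contradiction. It proves Theorem B and the bound on $T^*$ in Theorem A.

Finally, for (TF) the energy bound gives a uniform $C^{1/2}_x\cap C^{1/8}_t$ bound, and a solution that stays bounded away from zero continues smoothly [5]. Hence $h$ extends continuously to $T^*$, and its minimum at that time is zero. This completes the proof of Theorem A. ∎
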